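\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{introremark}{Remark}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cH}{\mathcal H}

\begin{document}

\title[Rational triviality of diagonal cycles]
{Rational Triviality of Diagonal Cycles on Kuga--Sato Varieties}
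\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A balanced triple of newforms determines diagonal cycles on products
of three Kuga--Sato varieties. The Beilinson--Bloch conjecture
predicts that these cycles vanish if the central value of the triple
product \(L\)-function is nonzero. We prove this for newforms of
trivial character, in all even weights and at all levels. The
vanishing holds in the Chow group with complex coefficients, for
every Hecke translate of the cycle, as soon as one finite local root
number is \(-1\).

We obtain the corresponding statement for CM cycles weighted by a
ring class character. Both proofs use a Hecke projector whose
translates at a discrete series prime span an irreducible
representation modulo rational equivalence. Its construction rests
on a polynomial relation for a good Hecke operator, due to Du.
\end{abstract}

\maketitle
{\small\tableofcontents}

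\section{Introduction}\label{sec:intro}

Gross and Kudla conjectured that the height of the modified diagonal
on the cube of a modular curve is the central derivative of a triple
product \(L\)-function \cite{GK,GS}. Darmon and Rotger defined the
analogous cycles in higher weight \cite{DR}. These cycles exist
whatever the sign of the functional equation. If the central value
is nonzero, the Beilinson--Bloch conjecture says that the Chow group
containing them is zero. Are the cycles then rationally equivalent
to zero? In weight two this is a theorem of Qiu and Zhang
\cite{QZ1,QZ2}. Theorem~\ref{thm:main} gives the answer for all
balanced triples of trivial character.

\subsection{Diagonal cycles}
Varieties are taken over \(\overline\Q\). Chow groups and Chow motives
have complex coefficients. Extension of the ground field from \(\Q\)
is injective on these groups, so a class defined over \(\Q\) which
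vanishes geometrically already vanishes over \(\Q\).

For an even integer \(b\ge2\) and \(n\ge3\), let \(M^b_n\) be Scholl's
Chow motive of cusp forms of weight \(b+2\) and full level \(n\)
\cite{Scholl}. It is a summand of the compactified \(b\)-fold power of
the universal elliptic curve \(E\). For \(b=0\) let \(M^0_n\) be
\(h^1\) of the compact modular curve. Put \(G=\PGL_2(\A_f)\). The
Hecke algebra \(\cH=C_c^\infty(G)\) acts on the system
\((M^b_n)_n\), as recalled in Section~\ref{sec:hecke}.

Let \(f\) be a newform of weight \(b+2\), level \(N\) and trivial
character. Write \(\pi_f=\bigotimes_p\pi_{f,p}\) for its
representation of \(G\). Proposition~\ref{prop:global} attaches to
\(f\) an element \(e_f\in\cH\) of level \(\Gamma_0(N)\). It acts as an
idempotent modulo rational equivalence, and on cohomology it is the
projector onto the two-dimensional space belonging to \(f\). We fix
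\(e_f\) once for each \(f\) and call its image \(M(f)\).

Now take three such forms \(f_i\) of weights \(k_i=b_i+2\). Assume
that they are \emph{balanced}: each \(k_i\) is smaller than the sum of
the other two. Put \(r=(b_1+b_2+b_3)/2\), and divide
\(\{1,\ldots,r\}\) into three subsets of sizes \(r-b_i\). Omitting the
coordinates in the \(i\)-th subset gives a map \(E^r\to E^{b_i}\). The
image of \(E^r\) in the product of the three targets has codimension
\(r+2\). We call its projection to
\(M_n^{b_1}\otimes M_n^{b_2}\otimes M_n^{b_3}\) the \emph{diagonal
cycle}. Apply operators \(e_{f_i}t_i\), with \(t_i\in\cH\), to the
diagonal cycle at a sufficiently deep level. After a normalization
by volume this gives a class
\begin{equation}\label{eq:cycle}
 \Delta(t_1,t_2,t_3)\in
 \CH^{r+2}\bigl(M(f_1)\otimes M(f_2)\otimes M(f_3)\bigr).
\end{equation}
It is homologically trivial, since the motive has cohomology only in
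degree \(2r+3\). The choice of the \(t_i\) includes all degeneracy
maps from higher levels.

\subsection{Vanishing in the Chow group}
The centre of \(L(f_1\otimes f_2\otimes f_3,s)\) is \(s=r+2\). Write
\(\epsilon_p\) for its local root number at \(p\).

\begin{theorem}[Vanishing of diagonal cycles]\label{thm:main}
Let \(f_1,f_2,f_3\) be a balanced triple of newforms of trivial
character. If \(\epsilon_p=-1\) for some prime \(p\), then
\[
 \Delta(t_1,t_2,t_3)=0\qquad\text{for all }t_1,t_2,t_3\in\cH .
\]
In particular this holds if the global root number is \(+1\), and
hence whenever \(L(f_1\otimes f_2\otimes f_3,r+2)\ne0\).
\end{theorem}

For example, \(f=\eta(\tau)^6\eta(3\tau)^6\) has weight six, level
three and \(a_3(f)=9\). Its component at \(3\) is the Steinberg
representation \(\St\), so \(\epsilon_3=-1\) for the triple
\((f,f,f)\). All the associated cycles of codimension eight vanish.

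The same argument bounds the span of the cycles when the test
functions vary at finitely many primes.

\begin{theorem}[Variation at finitely many primes]\label{thm:span}
Let \(S\) be a finite set of primes at which each \(\pi_{f_i,p}\) is
unramified or square-integrable. Let the \(t_i\) range over pure
tensors whose components outside \(S\) are fixed. Then the classes
\eqref{eq:cycle} span a space of finite dimension. If every
\(\pi_{f_i,p}\) with \(p\in S\) is square-integrable, the dimension is
at most one.
\end{theorem}

\begin{introremark}[Where rational equivalence enters]\leavevmode
\begin{enumerate}
\item \emph{Abel--Jacobi images.} The image of \eqref{eq:cycle} under
an Abel--Jacobi map depends only on the operators
\(\pi_{f_i}(e_{f_i}t_i)\). It is therefore an invariant trilinear form
on three irreducible representations. In Chow, the cycle might also
depend on Hecke operators which act as zero on cohomology.

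\item \emph{Supercuspidal primes.} Here a matrix coefficient belongs
to the Hecke algebra, and its translates span an irreducible
representation before any equivalence relation is imposed.

\item \emph{Special primes.} The matrix coefficients of \(\St\) do not
have compact support. The translates of a projector can then have a
one-dimensional constituent. Lemma~\ref{lem:steinberg} removes it
modulo rational equivalence.
\end{enumerate}
\end{introremark}

\subsection{CM cycles}
Let \(F\) be an imaginary quadratic field and \(\chi\) a ring class
character of \(F\). Weighting an orbit of CM cycles by \(\chi\) and
applying \(e_ft\) gives a class
\[
 Z_\chi(t)\in\CH^{k/2}(M(f)),\qquad t\in\cH,
\]
where \(k\) is the weight of \(f\). The definition is in
Section~\ref{sec:cm}. We impose no Heegner hypothesis, and the level
may share primes with the discriminant and with the conductor of
\(\chi\).

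\begin{theorem}[Vanishing of CM cycles]\label{thm:cm}
Let \(f\) be a newform of trivial character. If the root number of
\(L(f/F,\chi,s)\) is \(+1\), then \(Z_\chi(t)=0\) for all \(t\in\cH\).
In particular this holds whenever \(L(f/F,\chi,k/2)\ne0\).
\end{theorem}

\begin{introremark}[Scope of the results]\leavevmode
\begin{enumerate}
\item The theorems concern the special cycles. They do not show that
the whole Chow group vanishes.

\item If every finite root number is \(+1\), one expects all the
classes \eqref{eq:cycle} to lie on one line. We do not prove this.
Theorem~\ref{thm:span} is weaker, because the relation we use at a
good prime may have repeated roots.

\item That relation is available to us in even weight and at cyclic
level. Forms of nontrivial character are not treated.

\item The projector \(e_f\) has factors at primes dividing the level.
They act as the identity on the cohomology of \(f\), but our proofs
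use them.
\end{enumerate}
\end{introremark}

\subsection{Relation to earlier work}
Yuan, Zhang and Zhang regard Heegner points and modified diagonals
on Shimura curves as invariant functionals on automorphic
representations \cite{YZZ1,YZZ2}. We follow this point of view. The
existence of such functionals is governed by the theorems of Tunnell
and Saito \cite{Tunnell,Saito} and of Prasad \cite{Prasad1,Prasad2}.
For weight two and prime level, Lilienfeldt proved that the complex
Abel--Jacobi image of the relevant component of the modified diagonal
is torsion when the global sign is \(+1\) \cite{Lilienfeldt}. Qiu and
Zhang deduced vanishing in the Chow group from the absence of an
invariant trilinear form \cite{QZ1,QZ2}. The last step of our proof
is theirs. On a curve it applies directly, since an endomorphism of
\(h^1\) is determined by its action on cohomology.

In higher weight Scholl constructed the motive of a single newform
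modulo homological equivalence \cite{Scholl}. Qiu studied the Hecke
action on CM cycles modulo the kernel of the height pairing
\cite{Qiu}. Du proved that the generating series of Heegner cycles is
modular in the Chow group \cite{Du}. In the course of that work he
showed that a good Hecke operator satisfies a polynomial equation on
Scholl's Chow motive, with classical roots. He used this to exclude
the eigenvalues \(\pm(p+1)p^{b/2}\), in order to pass from untwisted
to twisted Heegner cycles. We quote his relation as
Theorem~\ref{thm:du} and do not reprove it. It is the main geometric
input here, and it gives the idempotents at good primes immediately.
Our contribution is the construction of the projectors at the
discrete series primes and their application to the cycles above.
The calculation at a special prime is a version of Ihara's lemma
\cite{Ribet} for Chow groups.

\subsection{Organization of the paper}
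Section~\ref{sec:hecke} defines the action of \(G\) on Chow groups and
states the relation at a good prime. Section~\ref{sec:projector}
constructs \(e_f\). Section~\ref{sec:diagonal} proves
Theorems~\ref{thm:main} and~\ref{thm:span}, and Section~\ref{sec:cm}
proves Theorem~\ref{thm:cm}.

\section{Hecke operators on Chow groups}\label{sec:hecke}

\subsection{Removing the cusps}
Write \(K(n)\subset\GL_2(\widehat\Z)\) for the principal congruence
subgroup. For an open subgroup \(K\subset K(3)\), let \(Y_K\) be the
open modular curve with all its geometric components, and let
\(U^b_K\) be the \(b\)-fold fibre power of \(E\to Y_K\). Denote by
\(\varepsilon_b\) the projector onto the classes which are odd in each
coordinate and alternating under permutations. For a smooth variety
\(T\) put
\[
 A^b_K(T)=
 \begin{cases}
 \varepsilon_b\CH^*(U^b_K\times T),&b>0,\\[2pt]
 \CH^*(Y_K\times T)\big/\bigl(\CH^0(Y_K)\otimes\CH^*(T)\bigr),&b=0.
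 \end{cases}
\]

On the Chow group of an elliptic curve over a smooth base, \([m]^*\)
is diagonalizable with eigenvalues \(1,m,m^2\), and it acts by \(m\) on
the odd part \cite{DM}. In particular \([m]^*\) is bijective. Since
translation by an \(m\)-torsion section fixes every class \([m]^*x\),
such a translation acts trivially. Scholl's projector thus acts as
\(\varepsilon_b\) on the open variety.

\begin{lemma}[Restriction to the open variety]\label{lem:open}
For \(K=K(n)\subset K(3)\) and smooth \(T\), restriction identifies
the \(M^b_n\)-summand of the Chow group of the compact variety times
\(T\) with \(A^b_K(T)\).
\end{lemma}
\begin{proof}
Suppose \(b>0\). Let \(W\) be the compactification and \(C\) the set of
cusps. Scholl's computation of the boundary \cite[\S\S1.3, 3]{Scholl},
in the form given by Wildeshaus \cite[\S3]{Wildeshaus}, is an exact
triangle of Voevodsky motives
\[
 M(U^b_K)^{\varepsilon}\longrightarrow M(W)^{\varepsilon}
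 \longrightarrow M(C)(b+1)[b+2]\longrightarrow .
\]
In codimension \(j\), the kernel and cokernel of restriction are
therefore controlled by
\[
 H^{i}_{\mathcal M}\bigl(C\times T,\Q(j-b-1)\bigr),
 \qquad i=2j-b-2,\ \ 2j-b-1 .
\]
Both degrees exceed twice the weight, so both groups are zero. Compare
\cite[Lemma~B.3]{Du}.

Suppose \(b=0\). By the Manin--Drinfeld theorem, the cusps of one
component have the same rational divisor class. Use this class to
split off \(h^0\) and \(h^2\). The classes supported over the cusps
then form the \(h^2\)-summand, and \(\CH^0(Y_K)\otimes\CH^*(T)\) is
the image of the \(h^0\)-summand. The localization sequence gives the
assertion.
\end{proof}

\subsection{The action of isogenies}
Let \(g\in\GL_2(\A_f)\), and choose \(K\) so that both \(K\) and
\(gKg^{-1}\) lie in \(K(3)\). Changing the level structure by \(g\)
gives an isomorphism \(\rho_g:Y_{gKg^{-1}}\to Y_K\) and a
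quasi-isogeny \(\phi_g:E\to\rho_g^*E\). Choose \(m\) such that
\(\phi=m\phi_g\) is an isogeny, and set
\begin{equation}\label{eq:action}
 g\cdot x=(\deg\phi)^{-b/2}\,(\phi^{\times b})^*\rho_g^*x .
\end{equation}
This is independent of \(m\), because \(([m]^{\times b})^*\) acts by
\(m^b\). We obtain a smooth representation of \(\GL_2(\A_f)\) on
\(\varinjlim_KA^b_K(T)\). By descent along finite \'etale covers, its
\(K\)-fixed vectors are \(A^b_K(T)\).

Rational scalars act trivially, so the centre acts through a compact
group. Let \(A^b(T)\) be the direct summand fixed by the centre. It
is a smooth representation of \(G\). An element of \(\cH\) acts by
averaging over the centre and then acting on \(A^b(T)\). These
operators commute with correspondences between smooth projective
varieties \(T\). By Lemma~\ref{lem:open} and Manin's identity
principle, they are morphisms between the Chow motives \(M^b_n\). An
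identity of operators which holds for every \(T\) is an identity of
such morphisms. On cohomology this is the usual action. Its part fixed
by the centre is \(\bigoplus_f\pi_f\otimes\C^2\), where \(f\) runs
over the newforms of weight \(b+2\) and trivial character.

\begin{lemma}[Quadratic twists]\label{lem:twist}
Let \(\psi\) be a continuous quadratic character of
\(\A_f^\times/\Q^\times_{>0}\simeq\widehat\Z^\times\). Then
\(A^b(T)\otimes(\psi\circ\det)\simeq A^b(T)\) as representations of
\(G\).
\end{lemma}
\begin{proof}
The geometric components of the tower form a torsor under
\(\A_f^\times/\Q^\times_{>0}\), on which \(g\) acts through
\(\det g\). Hence there is a locally constant function \(s\) on the
tower, with values \(\pm1\), such that \(g\cdot s=\psi(\det g)s\).
Multiplication by \(s\) is the required isomorphism.
\end{proof}

\subsection{The relation at a good prime}
Write \(K_0(h)\subset G\) for the subgroup of cyclic level \(h\). For
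\(p\nmid h\), let \(T_p\) be the correspondence given by the isogenies
of degree \(p\). We use the following result. It is established in
\cite[Propositions~6.3 and~6.6, and the first part of the proof of
Lemma~B.6]{Du}.

\begin{theorem}[Du]\label{thm:du}
Let \(b\ge2\) be even, \(h\ge1\) and \(p\nmid h\). On Scholl's Chow
motive of weight \(b+2\) and level \(\Gamma_0(h)\), the correspondence
\(T_p\) is annihilated by a nonzero polynomial with the following
property. Each root either lies in the interval
\([-2p^{(b+1)/2},2p^{(b+1)/2}]\), or equals
\(\zeta p^{b+1}+\zeta^{-1}\) for a root of unity \(\zeta\).
\end{theorem}

Put \(G_p=\PGL_2(\Q_p)\), \(K_p=\PGL_2(\Z_p)\) and
\(\cH_p=C_c^\infty(G_p)\). Give \(K_p\) volume one, and let \(\tau_p\)
be the characteristic function of
\(K_p\operatorname{diag}(p,1)K_p\). By \eqref{eq:action}, it acts at
cyclic level as \(p^{-b/2}T_p\).

\begin{corollary}\label{cor:polynomial}
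For every even \(b\ge0\) and \(p\nmid h\) there is a monic polynomial
\(P\) with \(P(\pm(p+1))\ne0\) such that \(P(\tau_p)\) is zero on
\(A^b(T)^{K_0(h)}\) for all \(T\).
\end{corollary}
\begin{proof}
For \(b\ge2\), divide the roots in Theorem~\ref{thm:du} by
\(p^{b/2}\). Their absolute values are then at most \(2\sqrt p<p+1\),
or at least \(p^2-p^{-1}>p+1\). For \(b=0\), endomorphisms of \(h^1\)
act faithfully on cohomology. Take the characteristic polynomial of
\(T_p\) there. Its roots have absolute value at most \(2\sqrt p\).
\end{proof}

\section{The projector of a newform}\label{sec:projector}

For a compact open subgroup \(J\subset G_p\), let \(e_J\in\cH_p\) be
the averaging idempotent. Products in \(\cH_p\) are convolutions, and
\(tg\) denotes the convolution of \(t\) with the point mass at \(g\).

Let \(\pi\) be an irreducible representation of \(G_p\), and let \(V\)
be a smooth one. We say that \(e\in\cH_p\) \emph{isolates \(\pi\) on
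\(V\)} if \(\pi(e)\) is an idempotent of rank one and, for all
\(t\in\cH_p\),
\begin{equation}\label{eq:isolate}
 \pi(et)=0\quad\Longrightarrow\quad et\text{ acts as zero on }V .
\end{equation}
The operators \(\pi(et)\) form a copy of the contragredient
\(\pi^\vee\) under right translation. So \eqref{eq:isolate} says that
the operators \(et\) on \(V\) form a quotient of \(\pi^\vee\).

\subsection{The Steinberg representation}
Let \(I\subset K_p\) be the Iwahori subgroup and let
\(w=\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)\). This
element normalizes \(I\) and has order two in \(G_p\). We use the same
letter for \(we_I\). In the algebra \(e_I\cH_pe_I\), whose unit is
\(e_I\), put
\[
 e_0=e_{K_p},\qquad e_1=we_0w,\qquad c=(e_0-e_1)^2 .
\]
The space \(\St^I\) is a line. On it \(e_0\) and \(e_1\) act as zero
and \(w\) acts as \(-1\).

\begin{lemma}[A projector at a special prime]\label{lem:steinberg}
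Let \(P\) be a monic polynomial with \(P(\pm(p+1))\ne0\). There is an
element \(e\in e_I\cH_pe_I\), depending only on \(P\), which isolates
\(\St\) on every smooth \(V\) such that \(P(\tau_p)P(-\tau_p)\) is zero
on \(V^{K_p}\).
\end{lemma}
\begin{proof}
\emph{Removing the old vectors.}
Expanding \(c=e_0+e_1-e_0e_1-e_1e_0\) gives
\[
 e_0c=ce_0=e_0-e_0e_1e_0 .
\]
Conjugation by \(w\) exchanges \(e_0\) and \(e_1\), so \(c\) commutes
with \(w\). The double coset \(K_pwK_p\) has volume \(p+1\). Hence
\(e_0we_0=\tau_p/(p+1)\), and
\begin{equation}\label{eq:central}
 ce_0=e_0-(e_0we_0)^2=e_0-\frac{\tau_p^2}{(p+1)^2}.
\end{equation}
Let \(\lambda\) run over the roots of \(P\), with multiplicity, and
define
\[
 Q(X)=\prod_\lambda
   \left(1-\frac{(p+1)^2X}{(p+1)^2-\lambda^2}\right),
 \qquad e=\frac{e_I-w}{2}\,Q(c).
\]
The denominators are nonzero by hypothesis. Equation
\eqref{eq:central} gives
\[
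 Q(c)e_0=\prod_\lambda
   \frac{\tau_p^2-\lambda^2e_0}{(p+1)^2-\lambda^2},
\]
which acts as zero on \(V\). We have obtained the two identities
\begin{equation}\label{eq:harmonic}
 ee_0=0,\qquad e(e_I+w)=0\qquad\text{on }V .
\end{equation}
Since \(Q(0)=1\), we also have \(\St(e)=\St(e_I)\).

\smallskip\noindent\emph{Cochains on the tree.}
The cosets \(Ig\) are the oriented edges of the Bruhat--Tits tree. The
edge \(Ig\) has origin \(K_pg\) and opposite edge \(Iwg\). Thus
\(e_I\cH_p\) is the vector space on the oriented edges. Let
\[
 R=e_0\cH_p+(e_I+w)\cH_p .
\]
This subspace is spanned by the sums of all edges with a given origin
and by the sums of two opposite edges. The quotient \(e_I\cH_p/R\) is
consequently the first cohomology of the tree with compact support.
That group is the space of locally constant functions on the ends
\(\mathbb P^1(\Q_p)\), modulo constants. It is the Steinberg
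representation, and in particular it is irreducible.

The map \(u\mapsto\St(u)\) on \(e_I\cH_p\) is nonzero, commutes with
right translation and kills \(R\). Its kernel is therefore exactly
\(R\). If \(\St(et)=0\), then \(\St(e_It)=0\), so \(e_It\in R\). By
\eqref{eq:harmonic}, the element \(et=e(e_It)\) acts as zero on \(V\).
\end{proof}

\subsection{The discrete series}
Fix an even \(b\ge0\) and an integer \(h\) prime to \(p\). Let \(K^p\)
be the part of \(K_0(h)\) away from \(p\), and consider the
representations
\[
 V(T)=A^b(T)^{K^p}
\]
of \(G_p\). No restriction is placed on the level at \(p\).

\begin{proposition}[Isolating a discrete series in Chow]
\label{prop:local}
Let \(\pi\) be an irreducible square-integrable representation of
\(G_p\), and let \(J\) be a compact open subgroup with
\(\dim\pi^J=1\). There is an element \(e_p\in e_J\cH_pe_J\) with
\(\pi(e_p)=\pi(e_J)\) which isolates \(\pi\) on \(V(T)\) for every
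\(T\). It acts on \(V(T)\) as an idempotent.
\end{proposition}
\begin{proof}
We first find an isolating element \(e\) without prescribing its level.

\smallskip\noindent\emph{The supercuspidal case.}
Take a unit vector \(v\in\pi\), and let
\(e(g)=d(\pi)\langle\pi(g^{-1})v,v\rangle\), where \(d(\pi)\) is the
formal degree. This function has compact support. By Schur
orthogonality, \(\pi(e)\) is the orthogonal projector onto \(\C v\).
For \(t\in\cH_p\) one has
\[
 (et)(g)=d(\pi)\,\bigl\langle\pi(t)\pi(g^{-1})v,v\bigr\rangle .
\]
If \(\pi(et)=0\), the image of \(\pi(t)\) is orthogonal to \(v\). Then
\(et\) is the zero function.

\smallskip\noindent\emph{The special case.}
Write \(\pi=\St\otimes(\mu\circ\det)\) with \(\mu^2=1\). Let \(\psi\)
be the character of \(\A_f^\times/\Q^\times_{>0}\) which equals \(\mu\)
on \(\Z_p^\times\) and is trivial on the units at all other primes.
The character \(\nu=\mu\psi_p\) of \(\Q_p^\times\) is unramified and
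has square one. Since \(\psi\circ\det\) is trivial on \(K^p\),
Lemma~\ref{lem:twist} gives
\[
 V(T)\otimes(\mu\circ\det)\simeq V(T)\otimes(\nu\circ\det).
\]
Twisting by \(\nu\) preserves the \(K_p\)-fixed vectors and multiplies
\(\tau_p\) by \(\nu(p)=\pm1\). The polynomial of
Corollary~\ref{cor:polynomial} therefore satisfies the hypothesis of
Lemma~\ref{lem:steinberg} for \(V(T)\otimes(\mu\circ\det)\), for all
\(T\) at once. Multiply the function given by that lemma by
\(\mu\circ\det\). This operation is an automorphism of \(\cH_p\) which
undoes the twist. The resulting element isolates \(\pi\) on \(V(T)\).

\smallskip\noindent\emph{Changing the vector.}
The image of \(\cH_p\) in \(\operatorname{End}(\pi)\) is
\(\pi\otimes\pi^\vee\). Both \(\pi(e)\) and \(\pi(e_J)\) have rank one.
We may thus choose \(a\in e_J\cH_p\) and \(a'\in\cH_pe_J\) such that
\(e_p=aea'\) satisfies \(\pi(e_p)=\pi(e_J)\). The operator \(\pi(a)\)
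is injective on the image of \(\pi(e)\). Hence \(\pi(e_pt)=0\) implies
\(\pi(ea't)=0\). Then \(ea't\), and with it \(e_pt\), acts as zero on
\(V(T)\). Finally, \eqref{eq:isolate} with \(t=e_p-e_J\) gives
\(e_p^2=e_p\) on \(V(T)\).
\end{proof}

\subsection{Assembling the local factors}
\begin{proposition}[The global projector]\label{prop:global}
Let \(f\) be a newform of weight \(b+2\), level \(N\) and trivial
character. There is a pure tensor \(e_f=\bigotimes_pe_{f,p}\in\cH\),
bi-invariant under \(K_0(N)\), with the following properties.
\begin{enumerate}
\item It is an idempotent on Scholl's Chow motive of level
\(\Gamma_0(N)\). On cohomology it is the projector onto
\(\pi_f^{K_0(N)}\otimes\C^2\).
\item If \(\pi_{f,p}\) is square-integrable, then \(e_{f,p}\) isolates
\(\pi_{f,p}\) on \(A^b(T)^{K_0(N)^p}\) for every \(T\).
\end{enumerate}
\end{proposition}
\begin{proof}
By strong multiplicity one, finitely many primes \(q\nmid N\)
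distinguish \(f\) from the other newforms of the same weight, trivial
character and level dividing \(N\). For each such \(q\), take the
polynomial \(P\) of Corollary~\ref{cor:polynomial} with \(h=N\). In
\(\C[X]/(P)\) there is an idempotent belonging to the root
\(q^{-b/2}a_q(f)\). Let \(e_{f,q}\) be a polynomial in \(\tau_q\)
representing it.

If \(\pi_{f,p}\) is square-integrable, apply
Proposition~\ref{prop:local}. Take for \(h\) the part of \(N\) prime
to \(p\), and for \(J\) the component of \(K_0(N)\) at \(p\). The
space \(\pi_{f,p}^J\) is the newvector line. At every remaining prime
take the averaging idempotent of the component of \(K_0(N)\).

These factors commute, and each is idempotent at level \(K_0(N)\). On
cohomology the factors at the primes \(q\) cut out
\(\pi_f^{K_0(N)}\otimes\C^2\). All other factors act as the identity
on this space.
\end{proof}

For each \(p\), define
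\[
 R_{f,p}=e_{f,p}\cH_p\big/
 \bigl\{u:\ u\text{ acts as zero on }A^b(T)^{K_0(N)^p}
          \text{ for all }T\bigr\}.
\]
The group \(G_p\) acts on it by right translation.

\begin{lemma}[The translates of the projector]\label{lem:translates}
For a pure tensor \(t\in\cH\), the operator \(e_ft\) depends on
\(t_p\) only through the class of \(e_{f,p}t_p\) in \(R_{f,p}\). If
\(\pi_{f,p}\) is square-integrable, \(R_{f,p}\) is a quotient of
\(\pi_{f,p}^\vee\). If \(p\nmid N\), it has finite length.
\end{lemma}
\begin{proof}
The part of \(e_ft\) away from \(p\) commutes with \(\cH_p\) and takes
values in the vectors fixed by \(K_0(N)^p\). Applying it first proves
the first assertion. The second is Proposition~\ref{prop:global}(2).

For \(p\nmid N\), Corollary~\ref{cor:polynomial} makes \(R_{f,p}\) a
subquotient of \(e_0\cH_p/P(\tau_p)e_0\cH_p\). This module is
generated by an \(I\)-fixed vector. The algebra \(e_I\cH_pe_I\) is
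generated by \(e_0\) and \(w\), and \(e_0we_0=\tau_p/(p+1)\). It
follows that
\[
 e_0\cH_pe_I=\C[\tau_p]e_0+\C[\tau_p]e_0w .
\]
The \(I\)-fixed vectors of our module thus have dimension at most
\(2\deg P\). Borel's equivalence between representations generated by
their \(I\)-fixed vectors and modules over \(e_I\cH_pe_I\)
\cite{Borel} shows that it has finite length.
\end{proof}

\section{Diagonal cycles and trilinear forms}\label{sec:diagonal}

\subsection{Invariance under isogenies}
Apply Lemma~\ref{lem:open} to one factor at a time. The Chow group of
\(M_n^{b_1}\otimes M_n^{b_2}\otimes M_n^{b_3}\) can then be computed on
the product of the three open varieties. The group \(G^3\) acts on the
part of the direct limit fixed by the three centres.

For \(K\subset K(3)\), take the image of
\[
 U^r_K\longrightarrow U_K^{b_1}\times U_K^{b_2}\times U_K^{b_3}
\]
and apply the three projectors \(\varepsilon_{b_i}\). Pass to the
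quotient defining \(A^0_K\) in each factor with \(b_i=0\), and average
over the three centres. Denote the result by \(\Delta_K\). Fix a Haar
measure on \(\GL_2(\A_f)\). If \(u\in\cH^{\otimes3}\) is right
invariant under \(K^3\), put
\begin{equation}\label{eq:theta}
 \Theta(u)=\vol(K)^{-2}\,u\cdot\Delta_K .
\end{equation}
The class \eqref{eq:cycle} is, by definition,
\[
 \Delta(t_1,t_2,t_3)
 =\Theta(e_{f_1}t_1\otimes e_{f_2}t_2\otimes e_{f_3}t_3).
\]

\begin{lemma}[The diagonal distribution]\label{lem:invariant}
The class \(\Theta(u)\) is independent of \(K\), and
\[
 \Theta\bigl(u\,(g,g,g)\bigr)=\Theta(u)\qquad(g\in G).
\]
\end{lemma}
\begin{proof}
\emph{Change of level.}
Let \(K'\subset K\) have index \(d\). The map \(U^r_{K'}\to U^r_K\)
has degree \(d\), so \(\Delta_{K'}\) pushes forward to \(d\Delta_K\).
The map on the triple product has degree \(d^3\). The average of
\(\Delta_{K'}\) over \(K^3\) is therefore \(d^{-2}\Delta_K\). The
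volume factor in \eqref{eq:theta} cancels \(d^{-2}\).

\smallskip\noindent\emph{Simultaneous isogenies.}
The image of \(U^r_K\) lies over the small diagonal of \(Y_K^3\).
Inside the fibre power \(U_K^{2r}\) over that diagonal, it is the
product of \(r\) relative diagonals in disjoint pairs of coordinates.
Projection onto the odd parts replaces each of them by the class
\(D\in\CH^1(E\times_{Y_K}E)\) which is its component odd in both
variables. Up to sign, \(D\) is the class of the Poincar\'e bundle.
For an isogeny \(\phi\) we thus have
\[
 (\phi\times\phi)^*D=(\deg\phi)\,D .
\]
Pullback by \(\phi\) in all \(2r\) coordinates multiplies the cycle by
\((\deg\phi)^r\). The three normalizing factors in \eqref{eq:action}
have product \((\deg\phi)^{-r}\). For sufficiently small \(K\), this
proves
\[
 (g,g,g)\cdot\Delta_K=\Delta_{gKg^{-1}} .
\]
The subgroups \(K\) and \(gKg^{-1}\) have the same volume, and the
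assertion follows.
\end{proof}

\subsection{The local obstruction}
We recall Prasad's theorem \cite{Prasad1,Prasad2}. For irreducible
smooth representations \(\sigma_1,\sigma_2,\sigma_3\) of \(G_p\),
\begin{equation}\label{eq:prasad}
 \dim\Hom_{G_p}(\sigma_1\otimes\sigma_2\otimes\sigma_3,\C)\le1 .
\end{equation}
Suppose that all three have infinite dimension. Then this space is
zero exactly when the root number of the triple is \(-1\), and in that
case all three representations are square-integrable. Every
irreducible representation of \(G_p\) is isomorphic to its
contragredient.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By linearity we may take the \(t_i\) to be pure tensors. Fix their
components away from \(p\). In any finite linear combination of
cycles, one level \(K\) can be used in \eqref{eq:theta} for all the
terms. Lemma~\ref{lem:translates}, applied in each factor, then shows
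that \(\Delta\) defines a trilinear map on
\(R_{f_1,p}\times R_{f_2,p}\times R_{f_3,p}\). By
Lemma~\ref{lem:invariant} this map factors through the coinvariants
\begin{equation}\label{eq:coinvariants}
 C_p=\bigl(R_{f_1,p}\otimes R_{f_2,p}\otimes R_{f_3,p}\bigr)_{G_p}.
\end{equation}

If \(\epsilon_p=-1\), the three representations \(\pi_{f_i,p}\) are
square-integrable. Each \(R_{f_i,p}\) is therefore a quotient of
\(\pi_{f_i,p}^\vee\simeq\pi_{f_i,p}\). The linear dual of \(C_p\)
embeds in the space \eqref{eq:prasad} for this triple, which is zero.
Hence \(C_p=0\), and all the cycles vanish.

For a balanced triple the root number at infinity is \(-1\)
\cite{Prasad1,DR}. The global sign is thus \(-\prod_p\epsilon_p\). If
it equals \(+1\), some \(\epsilon_p\) equals \(-1\). A nonzero central
value forces the global sign to be \(+1\), by the functional equation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:span}]
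The preceding argument applies at all primes of \(S\) together. It
shows that the span of the cycles is a quotient of
\(\bigotimes_{p\in S}C_p\). By Lemma~\ref{lem:translates}, the three
modules in \eqref{eq:coinvariants} have finite length. Coinvariants
are right exact, so \eqref{eq:prasad} bounds \(\dim C_p\) by the
product of the three lengths. At a square-integrable component the
length is at most one.
\end{proof}

\section{CM cycles and toric functionals}\label{sec:cm}

\subsection{The weighted orbit}
Let \(f\) have weight \(k=b+2\). Choose an elliptic curve \(E_0\) with
complex multiplication by \(F\), and a basis of its adelic Tate
module. This gives a point \(x\) of the modular tower and an embedding
\(\A_{F,f}^\times\subset\GL_2(\A_f)\). Let \(\delta\) be a nonzero
endomorphism of \(E_0\) of trace zero. Write \(D_\delta\) for the
component of its graph which is odd in both variables, and put
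\[
 z=\varepsilon_b\bigl(D_\delta^{\times b/2}\bigr)\in\CH^{b/2}(E_0^b).
\]
The class \(D_\delta\) is additive in \(\delta\). For a nonzero
endomorphism \(\alpha\) of \(E_0\),
\begin{equation}\label{eq:cm-invariant}
 (\alpha\times\alpha)^*D_\delta=D_{\bar\alpha\delta\alpha}
 =(\deg\alpha)\,D_\delta .
\end{equation}

The fibre of \(E\) at the image of \(xg\) in \(Y_K\) comes with a
quasi-isogeny to \(E_0\). Pull \(z\) back along it, with the
normalization of \eqref{eq:action}. Push the result into \(U^b_K\),
average over the centre, and call the class \([xg]_K\). By
\eqref{eq:cm-invariant}, it depends only on the coset \(F^\times gK\).
Define
\[
 Z_{\chi,K}=\int_{F^\times\backslash\A_{F,f}^\times}
              \chi(a)\,[xa]_K\,da .
\]
The group is compact and the integrand is locally constant, so this
is a finite sum. For \(u\in\cH\) right invariant under \(K\), put
\[
 \Theta_\chi(u)=\vol(K)^{-1}\,u\cdot Z_{\chi,K},
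 \qquad Z_\chi(t)=\Theta_\chi(e_ft).
\]

\begin{lemma}[The toric distribution]\label{lem:toric}
The class \(\Theta_\chi(u)\) is independent of \(K\), and
\(\Theta_\chi(ua)=\chi(a)\Theta_\chi(u)\) for
\(a\in\A_{F,f}^\times\).
\end{lemma}
\begin{proof}
If \(K'\subset K\) has index \(d\), the class \([xg]_{K'}\) pushes
forward to \([xg]_K\). Its average over \(K\) is \(d^{-1}[xg]_K\),
which proves independence of the level. The definition
\eqref{eq:action} gives \(a\cdot[xg]_K=[xga^{-1}]_{aKa^{-1}}\).
Changing the variable in the integral yields
\(a\cdot Z_{\chi,K}=\chi(a)Z_{\chi,aKa^{-1}}\).
\end{proof}

\subsection{The local obstruction}
Let \(\eta\) be the quadratic character of \(F\). Write
\(\epsilon_v(f,\chi)\) for the local root numbers of the
Rankin--Selberg product of \(f\) with the representation induced from
\(\chi\). By the theorem of Tunnell and Saito \cite{Tunnell,Saito},
\[
 \Hom_{F_p^\times}(\pi_{f,p},\chi_p^{\pm1})=0
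 \quad\Longleftrightarrow\quad
 \epsilon_p(f,\chi)\,\eta_p(-1)=-1 .
\]
If these conditions hold, \(\pi_{f,p}\) is square-integrable. The two
choices of exponent are equivalent, since an element of \(G_p\)
normalizes the torus and inverts \(\chi_p\).

\begin{proof}[Proof of Theorem~\ref{thm:cm}]
The discrete series of weight \(k\) has no vector fixed by
\(\mathrm{SO}_2(\mathbb R)\). The archimedean case of the same theorem
gives \(\epsilon_\infty(f,\chi)\eta_\infty(-1)=-1\). The product of all
the \(\eta_v(-1)\) is one. If the global root number is \(+1\), there
is consequently a prime \(p\) with
\(\epsilon_p(f,\chi)\eta_p(-1)=-1\).

Take \(t\) to be a pure tensor and fix its components away from \(p\).
By Lemma~\ref{lem:translates}, \(Z_\chi\) defines a linear map from
\(\pi_{f,p}^\vee\simeq\pi_{f,p}\) to the Chow group. By
Lemma~\ref{lem:toric}, its composite with any linear functional on
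that group belongs to
\(\Hom_{F_p^\times}(\pi_{f,p},\chi_p^{\pm1})=0\). Hence
\(Z_\chi(t)=0\).
\end{proof}

\end{document}
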